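\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,fullpage,paralist}
\usepackage[colorlinks]{hyperref}

\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bfE}{\mathbf{E}}
\newcommand{\bfN}{\mathbf{N}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\scrF}{\mathscr{F}}
\newcommand{\scrG}{\mathscr{G}}
\newcommand{\scrH}{\mathscr{H}}
\newcommand{\scrK}{\mathscr{K}}
\newcommand{\Mods}{\text{-}\mathrm{Mod}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\ms}{ss}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\re}{Re}
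\DeclareMathOperator{\St}{St}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{questions}[theorem]{Questions}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{An explicit algebra for perverse sheaves on any quasi-projective variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a complex quasi-projective variety with an arbitrary algebraic Whitney stratification.
We show that its perverse sheaves are the modules over an explicit finitely presented ring, defined over $\bbZ$.
The generators form finitely many complete systems of orthogonal idempotents, and the only other relations say that certain products of two generators vanish.
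We also prove a Zariski--van Kampen theorem: in every dimension, the category of perverse sheaves is determined by the braid monodromy of a single plane curve.
Recollement and intersection cohomology complexes are described by idempotents.

As an application, we describe perverse sheaves on all complex hyperplane arrangements, including the equivariant ones for complex reflection groups.
Descriptions of this kind were given for real arrangements by Kapranov--Schechtman, Weissman, and Bapat.
We also obtain a notion of perverse schober in arbitrary dimension whose Grothendieck group is a perverse sheaf.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a complex quasi-projective variety, possibly singular, and let $\calS$ be an algebraic Whitney stratification of $X$ with connected strata.
Fix a commutative noetherian ring $k$ of finite global dimension, such as $\bbZ$ or a field.
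We write $\Perv(X,\calS)$ for the category of perverse sheaves of $k$-modules whose cohomology is locally constant along $\calS$~\cite{BBD}, with no finiteness condition on stalks.
If there is only one stratum, this is the module category of the group ring of $\pi_1(X)$.
It is a long-standing problem to write down generators and relations for a ring that plays the same role in general (see, e.g., the introductions of~\cite{KapS} and~\cite{Bap}).

The gluing methods of~\cite{Bei,MV} add one stratum at a time.
Building on them, Gelfand--MacPherson--Vilonen~\cite{GMV} proved that a suitable quiver with relations exists, but their induction gives no formula for it.
The algebras of Polishchuk~\cite{Pol} are explicit, but they describe the larger category attached to a triangulation.
Presentations of $\Perv(X,\calS)$ itself have been found one family at a time: for normal crossings~\cite{GGM}, rank stratifications~\cite{BG}, Schubert stratifications~\cite{Bra,Vyb}, and smooth toric varieties~\cite{Gum}, among others.
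Kapranov and Schechtman~\cite{KapS} treated hyperplane arrangements defined over $\bbR$.
Following work of Weissman~\cite{Wei} on Coxeter arrangements, Bapat~\cite{Bap} recast their answer as a single vector space carrying a family of idempotents, and described recollement in these terms.
These arguments rely on the real faces.
To our knowledge, no comparable description was available even for a general complex arrangement.

The goal of this paper is to show that a description by idempotents exists for every $(X,\calS)$, and is given by one formula.
The setup is as follows; details are in Section~\ref{sec:algebra}.
We may assume that $X$ is closed in a vector space $V$.
Let $g$ be a generic quadratic form on $V$, or any other polynomial that is \emph{admissible} in the sense of Definition~\ref{def:admissible}.
For a generic linear form $y\in V^*$, the restrictions of $g+y$ to the strata have a fixed total number $N$ of critical points.
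The locus where two critical values have the same imaginary part cuts $V^*$ into finitely many \emph{chambers}, separated by \emph{walls}.
In each chamber we number the critical values by increasing imaginary part.

\begin{theorem}\label{thm:main}
Let $R$ be the ring generated by elements $e_{C,i}$, for each chamber $C$ and $1\le i\le N$, subject to the following relations.
\begin{compactenum}[(R1)]
\item For each $C$, the elements $e_{C,1},\ldots,e_{C,N}$ are orthogonal idempotents with sum $1$.
\item Suppose that $C$ and $C'$ lie on the two sides of a wall, in either order.
Let $(c_i)$ and $(c'_j)$ be the two resulting numberings of the critical values at a point of the wall.
Then
\[
e_{C',j}\,e_{C,i}=0\quad\text{unless}\quad c'_j-c_i\in\bbR_{\ge0}.
\]
\end{compactenum}
Set $R_k=R\otimes k$.
Then the functor
\[
\bfE(\scrF)=H^0_c(\{z\in X\mid \re g(z)\le t\};\scrF),\qquad t\gg0,
\]
lifts to an equivalence of categories $\Perv(X,\calS)\to R_k\Mods$.
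If $k$ is a field, then $\scrF$ has finite-dimensional stalks if and only if $\bfE(\scrF)$ is finite-dimensional.
\end{theorem}

Our other results are the following.
\begin{compactenum}[(1)]
\item Theorem~\ref{thm:braid} describes $\Perv(X,\calS)$ using only the braid monodromy of the plane curve traced out by the critical values along a generic line in $V^*$.
\item Theorem~\ref{thm:recollement} identifies every open/closed recollement with the recollement given by an idempotent of $R$.
Corollary~\ref{cor:ic} recovers the group ring of each stratum from $R$, and identifies the modules of all intersection cohomology complexes.
\item Theorem~\ref{thm:arrangement} specialises the description to an arbitrary complex hyperplane arrangement.
Theorem~\ref{thm:equivariant} is its equivariant analogue, and applies to every finite complex reflection group.
\item Section~\ref{subsec:schobers} defines perverse schobers on a stratified affine variety of any dimension.
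Proposition~\ref{prop:schobers} shows that they decategorify to perverse sheaves.
\end{compactenum}

The proof combines several known ideas.
We use Tamarkin's Fourier transform~\cite{Tam,GS}.
Stokes filtrations and their splitting over a half-turn come from the theory of irregular differential equations~\cite{BJL,Mal}; see~\cite{Sab} for quadratic exponents in one variable.
The condition at a crossing of a front appears in~\cite{STZ}, and (R2) is modelled on the wall-crossing of Lefschetz thimbles~\cite{CV,KSS}.
The new point is that, after twisting by $g$, the Fourier transform of any perverse sheaf is a \emph{constant} module with a varying filtration.
Moreover, this filtration is subject to no conditions in real codimension two or more (Proposition~\ref{prop:extension}).
So the singularities of the stratification never have to be analysed.

\section{An algebra attached to a stratified variety}\label{sec:algebra}
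The aim of this section is to make the statement of Theorem~\ref{thm:main} precise.

\subsection{Reduction to the affine case}
By~\cite[Lemme 1.5]{Jou}, there is an affine variety $\widetilde X$ and a locally trivial fibration $\widetilde X\to X$ with fibre $\bbC^r$.
The preimages of the strata form a Whitney stratification $\widetilde\calS$.
Since the fibres are contractible, pullback followed by the shift $[r]$ is an equivalence $\Perv(X,\calS)\to\Perv(\widetilde X,\widetilde\calS)$ (see~\cite[Section 2.7]{KS}).

So for the remainder of the paper, $X$ is a non-empty closed subvariety of a complex vector space $V$ of dimension $n$.
We regard sheaves on $X$ as sheaves on $V$.
Let $Y=V^*$, and set
\[
\Lambda=\bigcup_{S\in\calS}T^*_SV\subset V\times Y.
\]
By Whitney's condition (a), this is a closed subvariety of pure dimension $n$.

\subsection{Critical points}
Let $g$ be a polynomial on $V$, and set $f_y=g+y$ for $y\in Y$.
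A \emph{critical point} of $f_y$ is a critical point of its restriction to a stratum.
Thus the critical points of $f_y$ correspond to the points of the fibre over $y$ of the map
\[
\varpi\colon\Lambda\to Y,\qquad (z,\xi)\mapsto \xi-dg(z).
\]

\begin{definition}\label{def:admissible}
The polynomial $g$ is \emph{admissible} if $\varpi$ is a finite morphism.
\end{definition}

\begin{lemma}\label{lem:admissible}
A generic quadratic form is admissible.
\end{lemma}
\begin{proof}
The projectivisation of $\Lambda$ in $V\times\bbP(Y)$ has dimension at most $n-1$.
So its boundary at infinity $\Lambda_\infty\subset\bbP(V)\times\bbP(Y)$ has dimension at most $n-2$.
For a fixed point $([z],[\xi])$, the condition $dg(z)\in\bbC\xi$ has codimension $n-1$ in the space of quadratic forms.
Hence a generic $g$ is non-degenerate and satisfies this condition at no point of $\Lambda_\infty$.

Suppose that $(z_a,\xi_a)\in\Lambda$ tends to infinity while $\xi_a-dg(z_a)$ stays bounded.
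Then $z_a\to\infty$, and a subsequence of $([z_a],[\xi_a])$ converges to a point $([z],[dg(z)])$ of $\Lambda_\infty$.
This is a contradiction.
So $\varpi$ is a proper map of affine varieties, and is finite.
\end{proof}

From now on, fix an admissible $g$.
Where $\varpi$ is \'etale, $\Lambda$ is smooth, and so it coincides locally with a single $T^*_SV$.
The corresponding critical point $p$ of $f_y|_S$ is non-degenerate and varies holomorphically with $y$.
Its critical value $c_p(y)=f_y(p)$ satisfies
\[
dc_p=\langle p,dy\rangle.
\]
In particular, distinct critical points give functions $c_p$ with distinct differentials.
Let $Y^\circ$ be the set of $y$ over which $\varpi$ is \'etale and the critical values are distinct.
It follows that $Y^\circ$ is Zariski open and dense.
Let $N$ be the number of critical points for $y\in Y^\circ$.
Each stratum contains at least one of them, because each component of $\Lambda$ surjects onto $Y$.

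\subsection{The algebra $R$}
Let $\Xi\subset Y^\circ$ be the set where two critical values have the same imaginary part.
Locally it is the union of the smooth real analytic hypersurfaces $\im(c_p-c_{p'})=0$.
Let $B$ be the union of $Y\setminus Y^\circ$ and the set of points of $\Xi$ through which pass two distinct germs of these hypersurfaces.
Then $B$ is a closed semialgebraic subset of $Y$ of real codimension at least two.

\begin{definition}
A \emph{chamber} is a connected component of $Y^\circ\setminus\Xi$.
A \emph{wall} is a connected component of $\Xi\setminus B$.
\end{definition}

These sets are semialgebraic, so there are finitely many chambers and walls.
Near any of its points, a wall has two sides.
They lie in chambers $C$ and $C'$, which we allow to be equal.
A difference of two critical values that is real at one point of a wall stays real along the wall, and cannot change sign.
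So (R2) does not depend on the point chosen.
Therefore (R1) and (R2) define a finitely presented ring $R=R(X,\calS,g)$.

\begin{example}\label{ex:line}
Let $X=V=\bbC$, stratified by $\{0\}$ and its complement, and let $g=z^2/2$.
The critical values are $0$ and $-y^2/2$, so the chambers are the four quadrants.
Let $e_a$ be the idempotent of the value $-y^2/2$ in the $a$th quadrant.
Across the real axis, (R2) reads $e_b(1-e_a)=0$.
Across the imaginary axis, it reads $(1-e_b)e_a=0$.
So on a module, $e_2$ is the projector with the image of $e_1$ and the kernel of $e_3$, and $e_4$ is the projector with the image of $e_3$ and the kernel of $e_1$.
Given $e_1$ and $e_3$, these two projectors exist precisely when
\[
e_1e_3e_1+(1-e_1)\quad\text{and}\quad e_3e_1e_3+(1-e_3)
\]
are invertible.
Thus $R\otimes\bbC$ is the algebra that~\cite{Bap} attaches to the origin in $\bbR$.
\end{example}

\section{The Fourier transform with a potential}\label{sec:fourier}
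In this section we replace sheaves on $X$ by sheaves whose singularities lie along the graph of the critical values.

\subsection{Microlocal background}
We write $\MS(\scrG)$ for the microsupport of $\scrG$, and identify a complex covector with its real part.
Let $D^b_\calS(X)$ be the category of bounded complexes on $X$ with cohomology locally constant along $\calS$.
We use the following facts.
\begin{compactenum}[(M1)]
\item Microsupports are given by the usual formulas under pullback by a submersion and pushforward by a closed embedding.
The microsupport of a non-characteristic restriction lies in the projection of the original microsupport.
A complex has locally constant cohomology along the fibres of a submersion if and only if its microsupport annihilates these fibres~\cite[Section 5.4]{KS}.
\item Suppose that a smooth function on an open subset $\Omega$ of the cotangent bundle vanishes on $\MS(\scrG)\cap\Omega$.
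Then $\MS(\scrG)\cap\Omega$ is a union of its Hamiltonian trajectories~\cite[Proposition 6.5.2, Theorem 6.5.4]{KS}.
\item Every locally finite subanalytic partition is refined by a $\mu$-stratification.
A complex has locally constant cohomology along a $\mu$-stratification if and only if its microsupport lies in the union of the conormal bundles~\cite[Theorem 8.3.20, Proposition 8.4.1]{KS}.
Complex Whitney stratifications are $\mu$-stratifications~\cite{Tei,Tro}.
So $D^b_\calS(X)$ consists of the complexes with microsupport in $\Lambda$.
\item Let $\scrF\in D^b_\calS(X)$, and let $\lambda\in T^*_SV$ be a smooth point of $\Lambda$.
Modulo complexes whose microsupport omits $\lambda$, the object $\scrF$ is isomorphic to a constant complex $A_S[\dim S]$.
We call $A$ the \emph{Morse group} at $\lambda$; up to isomorphism it is locally constant in $\lambda$.
The complex $\scrF$ is perverse if and only if its Morse groups lie in degree zero~\cite[Proposition 6.6.1, Section 10.3]{KS}.
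\item Let $\pi\colon M\times U\to M$ be the projection, where $U$ is a real vector space.
If $(m;\eta)\in\MS(R\pi_!\scrG)$, then there are $(m_a,u_a;\eta_a,\omega_a)\in\MS(\scrG)$ with $(m_a;\eta_a)\to(m;\eta)$ and $\omega_a\to0$~\cite[Theorem 1.16]{GS}.
No properness is needed.
\end{compactenum}

For a manifold $M$, write $(t;\tau)$ for the coordinates on the factor $T^*\bbR$ of $T^*(M\times\bbR)$.
Tamarkin's category $\calT(M)$ is the full subcategory of objects $\scrG\in D^b(M\times\bbR)$ such that
\begin{equation}\label{eq:tamarkin}
R\Gamma_c(\{m\}\times(-\infty,t);\scrG)=0\quad\text{for all }(m,t).
\end{equation}
Equivalently, the natural map from the convolution $\scrG*k_{[0,\infty)}$ to $\scrG$ is an isomorphism.
Such objects satisfy $\MS(\scrG)\subset\{\tau\ge0\}$~\cite{Tam,GS}.
We set $\ms(\scrG)=\MS(\scrG)\cap\{\tau=1\}$.

\subsection{The transform}
Let $I\subset\bbR$ be a non-empty open interval.
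For $z\in V$ and $m=(y,\theta)\in Y\times I$, set
\[
h(z,m)=\re\bigl(e^{-i\theta}f_y(z)\bigr).
\]
Define the \emph{front} $\Delta\subset Y\times I\times\bbR$ and its lift $\Sigma\subset\{\tau=1\}$ by
\[
\Delta=\{(m,h(z,m))\},\qquad \Sigma=\{(m,h(z,m);\,dt-\partial_mh(z,m))\},
\]
where $z$ runs over the critical points of $f_y$.
Since $g$ is admissible, both are proper over $Y\times I$ with finite fibres.
Over $Y^\circ\times I$, the front is locally the union of the graphs of the functions $h_p(m)=\re(e^{-i\theta}c_p(y))$, and $\Sigma$ consists of the covectors $dt-dh_p$.
Let $\calT_\Sigma\subset\calT(Y\times I)$ be the full subcategory defined by $\ms(\scrG)\subset\Sigma$.

Define $\Phi\colon\calT(V\times I)\to\calT(Y\times I)$ as follows: pull back along
\[
(z,y,\theta,t)\mapsto(z,\theta,t-h(z,y,\theta)),
\]
and then take the direct image with proper supports along $z$.
For $\scrF\in D^b(V)$, set
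\[
\bfT(\scrF)=\Phi(\scrF\boxtimes k_{I\times[0,\infty)}).
\]
By base change, its stalks are
\begin{equation}\label{eq:stalk}
\bfT(\scrF)_{(m,t)}=R\Gamma_c(\{z\mid h(z,m)\le t\};\scrF).
\end{equation}

The next lemma is a version with parameters of a theorem of Tamarkin~\cite{Tam}.
Define a diffeomorphism between the loci $\{\tau=1\}$ over $V\times I\times\bbR$ and $Y\times I\times\bbR$ by
\[
\chi(z,\theta,s;\zeta,\upsilon)=(y,\theta,s+h;\,-\partial_yh,\,\upsilon-\partial_\theta h),
\]
where $y$ is the unique solution of $\partial_zh(z,y,\theta)=\zeta$.

\begin{lemma}\label{lem:fourier}
The functor $\Phi$ is an equivalence, and $\ms(\Phi\scrH)=\chi(\ms(\scrH))$.
\end{lemma}
\begin{proof}
Define $\Phi'$ by pulling back along $(z,y,\theta,s)\mapsto(y,\theta,s+h)$, taking the direct image with proper supports along $y$, and shifting by $[2n]$.
Both functors commute with convolution, so they preserve~\eqref{eq:tamarkin}.
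Since $\scrH\cong\scrH*k_{[0,\infty)}$, the kernel of $\Phi'\Phi$ is obtained by integrating over $y$ the constant sheaf $k[2n]$ on the set
\[
\{s\le s'+h(z',y,\theta)-h(z,y,\theta)\}.
\]
For $z\ne z'$, this condition defines a closed half-space in $Y$, which has no compactly supported cohomology.
For $z=z'$, it defines all of $Y$ if $s\le s'$, and the empty set otherwise.
So $\Phi'\Phi\scrH\cong\scrH*k_{[0,\infty)}\cong\scrH$.
The same argument applies to $\Phi\Phi'$, because $h(z,y,\theta)-h(z,y',\theta)$ is linear in $z$.

By (M1) and (M5), a point of $\ms(\Phi\scrH)$ is a limit of points
\[
(y_a,\theta_a,s_a+h;\,-\partial_yh,\,\upsilon_a-\partial_\theta h),
\]
where $(z_a,\theta_a,s_a;\zeta_a,\upsilon_a)\in\ms(\scrH)$ and $\zeta_a-\partial_zh\to0$.
Here $h$ and its derivatives are evaluated at $(z_a,y_a,\theta_a)$.
Since $\partial_yh=\re\langle e^{-i\theta_a}z_a,dy\rangle$ converges, so does $z_a$, and hence so do $\zeta_a$, $s_a$, and $\upsilon_a$.
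Therefore $\ms(\Phi\scrH)\subset\chi(\ms(\scrH))$.
In the same way $\ms(\Phi'\scrG)\subset\chi^{-1}(\ms(\scrG))$, since there the convergence of $z_a$ and of $\partial_zh$ forces that of $y_a$.
The two inclusions give equality.
\end{proof}

\begin{proposition}\label{prop:derived}
The functor $\bfT\colon D^b_\calS(X)\to\calT_\Sigma$ is an equivalence.
\end{proposition}
\begin{proof}
Since $\Lambda$ is stable under complex scaling of covectors, $\chi^{-1}(\Sigma)$ is the set where $(z,\zeta)\in\Lambda$ and $s=\upsilon=0$.
Suppose that $\scrH\in\calT(V\times I)$ has $\ms(\scrH)$ in this set.
By (M1), $\scrH$ is locally constant in $s$ away from $s=0$.
Then~\eqref{eq:tamarkin} shows that it vanishes for $s<0$, and is constant on each half-line $s\ge0$.
So $\scrH\cong\scrF'\boxtimes k_{[0,\infty)}$ for some $\scrF'\in D^b(V\times I)$.

For any $\scrF'$, the complex $\scrF'\boxtimes k_{(0,\infty)}$ has microsupport in $\{\tau\le0\}$, and so
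\[
\ms(\scrF'\boxtimes k_{[0,\infty)})=\ms(\scrF'\boxtimes k_{\{0\}})=\MS(\scrF')\times\{s=0\}.
\]
By (M1) and (M3), our condition on $\scrH$ therefore says exactly that $\scrF'\cong\scrF\boxtimes k_I$ with $\scrF\in D^b_\calS(X)$.
The functor $\scrF\mapsto\scrF\boxtimes k_{I\times[0,\infty)}$ is fully faithful, so Lemma~\ref{lem:fourier} completes the proof.
\end{proof}

\begin{lemma}\label{lem:front}
If $\scrG\in\calT_\Sigma$, then every non-zero covector of $\MS(\scrG)$ lies in $\bbR_{>0}\Sigma$.
In particular, $\scrG$ is locally constant off $\Delta$.
It vanishes below $\Delta$.
\end{lemma}
\begin{proof}
Below $\Delta$, the complex $\scrG$ is constant in $t$, so it vanishes by~\eqref{eq:tamarkin}.
Since $\Sigma$ is proper over $Y\times I$, the union of $\bbR_{>0}\Sigma$ and the zero section is closed.
Let $\Omega$ be its complement.
Then $\tau$ vanishes on $\MS(\scrG)\cap\Omega$, and $\Omega$ contains all non-zero covectors with $\tau=0$.
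By (M2), the set $\MS(\scrG)\cap\Omega$ is invariant under translation in $t$.
It has no points below $\Delta$, so it is empty.
\end{proof}

\subsection{Perversity}
Let $\scrG\in\calT_\Sigma$.
By~\eqref{eq:tamarkin}, for $t<t'$ we have \emph{transition maps}
\begin{equation}\label{eq:transition}
\scrG_{(m,t')}\xleftarrow{\ \sim\ }R\Gamma(\{m\}\times[t,t'];\scrG)\longrightarrow\scrG_{(m,t)}.
\end{equation}
They are isomorphisms if $\{m\}\times(t,t']$ misses $\Delta$.
Call $m_0\in Y^\circ\times I$ \emph{generic} if the numbers $h_p(m_0)$ are distinct.
In that case the \emph{jump} of $\scrG$ at $p$ is the fibre of the transition map across $t_0=h_p(m_0)$.
It equals
\begin{equation}\label{eq:jump}
\bigl(R\Gamma_{\{\varphi\ge0\}}\scrG\bigr)_{(m_0,t_0)},\qquad\text{where }\varphi=t-h_p(m).
\end{equation}
We say that $\scrG$ is \emph{pure} if all such jumps lie in degree zero.

\begin{proposition}\label{prop:jump}
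The jump of $\bfT(\scrF)$ at $p$ is the Morse group of $\scrF$ at $\lambda=(p,\partial_zh(p,m_0))$.
Consequently, $\bfT$ is an equivalence from $\Perv(X,\calS)$ to the category of pure objects.
\end{proposition}
\begin{proof}
Formula~\eqref{eq:jump}, applied to $\bfT(\scrF)$, defines a triangulated functor of an arbitrary $\scrF\in D^b(V)$.
By Lemma~\ref{lem:fourier}, it vanishes when $\lambda\notin\MS(\scrF)$.
Let $S$ be the stratum of $p$, and let $d=\dim S$.
By (M4), we may replace $\scrF$ by $A_K[d]$, where $K$ is a small closed ball around $p$ in $S$.

Use the coordinates $(z,m,s)$, where $s=t-h(z,m)$.
Then $\bfT(A_K)$ is the proper direct image of the constant complex $A$ on $\{z\in K,\ s\ge0\}$, and
\[
\varphi=s+h(z,m)-h_p(m).
\]
Local cohomology commutes with direct image, so we may compute it upstairs, along the fibre over $(m_0,t_0)$.
If $z\ne p$, then $\partial_y\varphi\ne0$, while the complex is constant in $y$.
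So these points contribute nothing.
At $z=p$ we have $s=0$.
The Morse lemma with parameters gives coordinates $u,v\in\bbR^d$ on $S$ in which $\varphi=s+|u|^2-|v|^2$.
The set $\{s\ge0,\ \varphi<0\}$ is then locally homotopy equivalent to a sphere of dimension $d-1$.
So the local cohomology of $A[d]$ is $A$, as claimed.

The covectors $\lambda$ that arise are dense in $\Lambda$.
The last statement now follows from (M4) and Proposition~\ref{prop:derived}.
\end{proof}

\section{Comparisons between modules, filtrations, and perverse sheaves}
We now translate pure objects into linear algebra.
This proves Theorem~\ref{thm:main}, and also gives the description by braid monodromy.

\subsection{Stokes systems}
\begin{definition}
Let $Y'\subset Y^\circ$ be open.
A \emph{Stokes system} on $Y'\times I$ is a $k$-module $E$ with submodules $E(m,t)$, for $m\in Y'\times I$ and $t\in\bbR$, satisfying the following condition.
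Locally in $m$, there is a decomposition $E=\bigoplus_pE_p$ indexed by the critical points such that
\begin{equation}\label{eq:split}
E(m,t)=\bigoplus_{h_p(m)>t}E_p.
\end{equation}
We then say that the decomposition \emph{splits} these filtrations.
A morphism is a linear map that respects all the submodules.
We denote this category by $\St(Y'\times I)$.
\end{definition}

First consider the case where only $\theta$ varies.
Fix finitely many distinct complex numbers $c_p$, and draw the curves $t=h_p(\theta)=\re(e^{-i\theta}c_p)$.
Consider submodules $E(\theta,t)\subset E$ that are decreasing and right continuous in $t$, and locally constant off the curves.
Assume that they equal $E$ below all the curves, and $0$ above all of them.

Suppose that $r\ge2$ of the curves meet at a point.
Their slopes $\im(e^{-i\theta}c_p)$ are distinct, and we number them by increasing slope.
Let $E^\uparrow$ and $E^\downarrow$ be the submodules in the sectors directly above and below the point.
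Let $E_j^-$ and $E_j^+$ be those in the left and right sectors between the curves $j$ and $j+1$.
We say that the crossing is \emph{exact} if
\begin{equation}\label{eq:exact}
E_j^-\cap E_j^+=E^\uparrow\quad\text{and}\quad E_j^-+E_j^+=E^\downarrow\qquad\text{for }0<j<r.
\end{equation}
This clearly holds if the filtrations are locally split.

\begin{lemma}\label{lem:half-turn}
Suppose that the numbers $h_p(\theta_0)$ are distinct, and that all crossings are exact.
Then a unique decomposition splits the filtrations for all $\theta\in[\theta_0,\theta_0+\pi]$.
It is determined by the filtrations at the two endpoints.
\end{lemma}
\begin{proof}
Any two curves cross exactly once over this interval.
So for small $\epsilon>0$ we must have
\[
E_p=E(\theta_0,h_p(\theta_0)-\epsilon)\cap E(\theta_0+\pi,h_p(\theta_0+\pi)-\epsilon),
\]
which proves uniqueness.
We prove existence by induction on the number of curves.

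Let $p$ be the top curve at $\theta_0$.
It crosses every other curve downwards, so it has the smallest slope at each of its crossings.
These crossings cut it into arcs numbered $0,\ldots,l$.
Let $A_a\subset A'_a$ be the submodules just above and just below the $a$th arc.
Then $A_0=0$ and $A'_l=E$.
The case $j=1$ of~\eqref{eq:exact} gives
\[
A'_a\cap A_{a+1}=A_a,\qquad A'_a+A_{a+1}=A'_{a+1}.
\]
Set $E_p=A'_0$ and $E'=A_l$.
It follows inductively that $A'_a=A_a\oplus E_p$ for all $a$.
In particular, $E=E'\oplus E_p$.

Above the curve $p$ we have $E(\theta,t)\subset E'$, and below it we have $E(\theta,t)\supset E_p$.
So every $E(\theta,t)$ is compatible with this direct sum.
The submodules $E(\theta,t)\cap E'$ do not change across the curve $p$.
They have exact crossings for the remaining curves, since~\eqref{eq:exact} passes to direct summands.
We conclude by induction.
\end{proof}

\subsection{Stokes systems and perverse sheaves}
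In this subsection, $Y'$ denotes either $Y^\circ$ or $Y\setminus B$.
In both cases, $Y\setminus Y'$ is a closed semialgebraic set of real codimension at least two.

\begin{proposition}\label{prop:extension}
There is a fully faithful functor from $\St(Y'\times I)$ to the pure objects of $\calT_\Sigma$.
It sends $E$ to a sheaf whose stalks over $Y'\times I$ are $E/E(m,t)$.
\end{proposition}
\begin{proof}
The function $(m,t)\mapsto E(m,t)$ is locally constant off $\Delta$.
Removing a set of codimension two does not disconnect a ball.
So this function extends uniquely to a locally constant function on $(Y\times I\times\bbR)\setminus\Delta$, which is still decreasing in $t$.
Extend it to $\Delta$ by setting $E(m,t)=E(m,t+\epsilon)$ for small $\epsilon>0$.
An element of $E(m,t)$ then lies in $E(m',t')$ for all nearby $(m',t')$.
So these submodules are the stalks of a subsheaf $\scrK$ of the constant sheaf $E$.

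Let $\scrG=E/\scrK$.
On each vertical line, $\scrG$ is an iterated extension of constant sheaves on half-lines $[a,\infty)$.
Hence $\scrG\in\calT(Y\times I)$, and in particular $\MS(\scrG)\subset\{\tau\ge0\}$.

We now show that $\ms(\scrG)\subset\Sigma$.
As in Lemma~\ref{lem:front}, let $\Omega$ be the open set of non-zero covectors outside $\bbR_{>0}\Sigma$.
Over $Y'\times I$, the sheaf $\scrG$ is locally $\bigoplus_p(E_p)_{\{t\ge h_p\}}$, and off $\Delta$ it is locally constant.
So $\MS(\scrG)\cap\Omega$ lies over
\[
\Delta'=\Delta\cap\bigl((Y\setminus Y')\times I\times\bbR\bigr).
\]
Since $\Delta$ has finite fibres over $Y\times I$, the set $\Delta'$ has codimension at least three.

The stalk of $\scrK$ at a point is the intersection of its values on the adjacent components of the complement of $\Delta$.
So $\scrG$ is locally constant along a subanalytic $\mu$-stratification with connected strata, which we take to be compatible with $\Delta'$.
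Suppose that $\MS(\scrG)\cap\Omega$ is non-empty.
Let $Q\subset\Delta'$ be a stratum of largest dimension over which it has a point, and let $U$ be the intersection of $\Omega$ with the conormal bundle of $Q$.
Each fibre of $U\to Q$ is a vector space of dimension at least three, with the origin and finitely many rays removed.
So $U$ is a connected Lagrangian submanifold.

By (M3) and the choice of $Q$, the set $\MS(\scrG)$ is contained in $U$ in a neighbourhood of $U$.
The Hamiltonian vector fields of the functions vanishing on $U$ span its tangent spaces.
So (M2) shows that $\MS(\scrG)\cap U$ is open in $U$.
It is also closed and non-empty, and hence $U\subset\MS(\scrG)$.
However, $Q$ contains no vertical segment, so $\partial_t$ fails to be tangent to $Q$ at some point.
Therefore $U$ contains a covector with $\tau<0$, which is a contradiction.

We conclude that $\scrG\in\calT_\Sigma$.
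Its jumps are the modules $E_p$, so it is pure.
Finally, a morphism between two such sheaves restricts above $\Delta$ to a linear map $E\to E'$.
Since it commutes with the transition maps $E\to E/E(m,t)$, it is induced by this linear map.
So the functor is fully faithful.
\end{proof}

\begin{proposition}\label{prop:stokes}
For $I=\bbR$, every pure object comes from a Stokes system on $Y^\circ\times\bbR$.
\end{proposition}
\begin{proof}
Let $\scrG$ be pure.
Over a generic $m$, its stalks lie in degree zero and its transition maps are surjective.
The same holds over every $m$: we can move any two points of a vertical line slightly upwards off $\Delta$, and then perturb $m$ using Lemma~\ref{lem:front}.
So $\scrG$ is a sheaf.
The region above $\Delta$ is contractible, so $\scrG$ is constant there, with some value $E$.

The maps~\eqref{eq:transition} give surjections $E\to\scrG_{(m,t)}$.
They form a morphism of sheaves, because a section over a compact segment extends to a neighbourhood.
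Let $\scrK$ be its kernel, with stalks $E(m,t)$.
These are decreasing and right continuous in $t$, and locally constant off $\Delta$.
So $\scrG$ is recovered from them as in Proposition~\ref{prop:extension}, and it remains to check~\eqref{eq:split}.

Fix $y\in Y^\circ$, and restrict $\scrK$ to the $(\theta,t)$-plane over $y$.
By Lemma~\ref{lem:front}, this restriction is non-characteristic, and its non-zero covectors are conormal to the curves $t=h_p(\theta)$.
Consider a crossing $(\theta_1,t_1)$.
Choose $b$ strictly between the slopes of the curves $j$ and $j+1$, and set $\psi=t-t_1-b(\theta-\theta_1)$.
Then $d\psi$ is not in the microsupport at the crossing.
So for a small disc $D$ around the crossing,
\[
E^\uparrow=\scrK_{(\theta_1,t_1)}\xrightarrow{\ \sim\ }R\Gamma(D\cap\{\psi<0\};\scrK).
\]
The half-disc is the product of an open arc and a radial interval, compatibly with the curves.
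Along the arc, $\scrK$ increases from $E_j^-$ to $E^\downarrow$, and then decreases to $E_j^+$.
Cover the arc by two subarcs that overlap in the bottom sector.
By Mayer--Vietoris, the right-hand side is the two-term complex $E_j^-\oplus E_j^+\to E^\downarrow$.
This proves~\eqref{eq:exact}.

Now take any $(y,\theta)\in Y^\circ\times\bbR$, and choose a generic $(y,\theta_0)$ with $\theta_0<\theta<\theta_0+\pi$.
Lemma~\ref{lem:half-turn} gives a splitting over $[\theta_0,\theta_0+\pi]$.
The flags at the two endpoints do not change when $y$ moves slightly.
So the same decomposition works for all nearby $y$.
\end{proof}

\begin{theorem}\label{thm:stokes}
For every $I$, there is an equivalence $\Perv(X,\calS)\to\St(Y'\times I)$.
The Stokes system of $\scrF$ has underlying module $\bfE(\scrF)$, and extends to $Y^\circ\times\bbR$.
\end{theorem}
\begin{proof}
The last two propositions give functors
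\[
\Perv(X,\calS)\to\St(Y^\circ\times\bbR)\to\St(Y'\times I)\to\{\text{pure objects over }Y\times I\}.
\]
The composition is $\bfT$, which is an equivalence by Proposition~\ref{prop:jump}.
The last functor is fully faithful.
So the composition of the first two is an equivalence.
The underlying module is computed by~\eqref{eq:stalk} at $m=(0,0)$.
\end{proof}

\subsection{Equivalence of categories}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $I=(-\pi/2,\pi/2)$ and $Y'=Y\setminus B$.
For critical points at $y\in Y^\circ$, write $p\preceq p'$ if $c_{p'}-c_p\in\bbR_{\ge0}$.
This holds if and only if $h_{p}(y,\theta)\le h_{p'}(y,\theta)$ for all $\theta\in I$, and then the inequality is strict unless $p=p'$.
So if a decomposition splits a Stokes system along all of $\{y\}\times I$, then
\begin{equation}\label{eq:intersection}
\bigcap_{\theta\in I}\ \bigcap_{t<h_p(y,\theta)}E(y,\theta,t)=\bigoplus_{p'\succeq p}E_{p'}.
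\end{equation}

By (R1), an $R_k$-module $E$ has one decomposition for each chamber.
At a point $y_0$ of a wall, the two sides give decompositions $(E_p)$ and $(E'_p)$, both indexed by the critical points of $f_{y_0}$.
Relation (R2) says exactly that
\begin{equation}\label{eq:wall}
\bigoplus_{p'\succeq p}E_{p'}=\bigoplus_{p'\succeq p}E'_{p'}\quad\text{for all }p.
\end{equation}

We define a functor $\bfN\colon R_k\Mods\to\St(Y'\times I)$ by using~\eqref{eq:split} over each chamber.
Let $\theta_0\in I$.
For $m$ near $(y_0,\theta_0)$, each set $\{p\mid h_p(m)>t\}$ is upward closed for the order $\preceq$ at $y_0$.
By~\eqref{eq:wall}, the two decompositions therefore define the same filtrations near $(y_0,\theta_0)$.
So we obtain a Stokes system on $Y'\times I$.

In a chamber the order $\preceq$ is trivial, so~\eqref{eq:intersection} recovers each $e_{C,i}E$ from $\bfN(E)$.
Hence $\bfN$ is fully faithful.

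Now consider the Stokes system of a perverse sheaf $\scrF$, which extends to $Y^\circ\times\bbR$.
For $y$ in a chamber $C$, Lemma~\ref{lem:half-turn} gives a splitting over $[-\pi/2,\pi/2]$.
It is locally constant in $y$, and hence constant on $C$.
Let $e_{C,i}$ act by the corresponding projectors.
The filtrations are locally constant off $\Delta$ and right continuous.
So at a point $y_0$ of a wall, the decompositions from both sides split the system along $\{y_0\}\times I$.
Then~\eqref{eq:intersection} implies~\eqref{eq:wall}.
Thus $\bfE(\scrF)$ is an $R_k$-module, and $\bfN$ sends it to the Stokes system of $\scrF$.
The equivalence now follows from Theorem~\ref{thm:stokes}.

Finally, let $k$ be a field, and fix $\theta$.
The stalks of $\bfT(\scrF)$ are computed from $\scrF$ as compactly supported cohomology of semialgebraically constructible complexes.
The functor $\Phi'$ computes the stalks of $\scrF$ from $\bfT(\scrF)$ in the same way.
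So one has finite-dimensional stalks if and only if the other does.
The stalks of $\bfT(\scrF)$ are $\bfE(\scrF)$ and quotients of it, and the last statement follows.
\end{proof}

\subsection{A Zariski--van Kampen theorem}
Let $\Conf_N$ be the space of $N$-element subsets of $\bbC$, with a basepoint whose elements have distinct real parts.
Its fundamental group is the braid group $\Br_N$.
Let $\sigma_j$ be the clockwise half-twist of the points with the $j$th and $(j+1)$st largest real parts.

Taking critical values defines a map $Y^\circ\to\Conf_N$.
Let $\Gamma\subset\Br_N$ be the image of $\pi_1(Y^\circ)$.
If $\ell\subset Y$ is a generic affine line, then $\pi_1(\ell\cap Y^\circ)$ surjects onto $\pi_1(Y^\circ)$ by Zariski's theorem (see~\cite[Chapter 4]{Dim}).
So $\Gamma$ is the \emph{braid monodromy group} of the plane curve
\[
\{(y,c)\in\ell\times\bbC\mid c\text{ is a critical value of }f_y\}.
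\]

\begin{definition}
A \emph{helix} on a module $E$ is a sequence of flags $0=F^a_0\subset\cdots\subset F^a_N=E$, indexed by $a\in\bbZ$, such that $E=F^a_i\oplus F^{a+1}_{N-i}$ for all $a$ and $i$.
Let $\sigma_j$ act on a helix by the simultaneous replacements
\begin{equation}\label{eq:mutation}
F^a_i\ \longmapsto\ F^a_{i-1}+\bigl(F^a_{i+1}\cap F^{a+1}_{N-i}\bigr),\qquad
i=\begin{cases}j&\text{if $a$ is even},\\ N-j&\text{if $a$ is odd}.\end{cases}
\end{equation}
A morphism of helices is a linear map that respects all the flags.
\end{definition}

The name is borrowed from the theory of exceptional collections.
For a related use of braid-invariant linear algebra in knot theory, see~\cite{BEY}.

\begin{theorem}\label{thm:braid}
Formula~\eqref{eq:mutation} defines an action of $\Br_N$ on the set of helices on $E$.
The category $\Perv(X,\calS)$ is equivalent to the category of $k$-modules with a helix fixed by $\Gamma$.
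\end{theorem}
\begin{proof}
For $c\in\Conf_N$, let $\calH(c)$ be the set of locally split families of filtrations on $E$, parametrised by $\theta\in\bbR$, with exponents $c$.
Choose $\theta_0$ such that the numbers $h_p(\theta_0)$ are distinct.
By Lemma~\ref{lem:half-turn}, the flags at the angles $\theta_0+a\pi$ form a helix, which determines the family.
Conversely, two consecutive flags of a helix are both split by the submodules $F^a_i\cap F^{a+1}_{N-i+1}$.
These decompositions define a family over the successive half-turns.
So $\theta_0$ gives a bijection from $\calH(c)$ to the set of helices, which we call a chart.

The change of chart between two fixed angles is given by sums and intersections of submodules.
It depends only on the orderings of the $h_p$ at these angles, so it is locally constant in $c$.
The sets $\calH(c)$ therefore form a covering space of $\Conf_N$.

We compute its monodromy along $\sigma_j$.
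The chart $\theta_0=0$ is valid except at the instant when two real parts agree.
It coincides with the chart $-\epsilon$ just before this instant, and with the chart $\epsilon$ just after.
The flag at $a\pi+\epsilon$ is obtained from the one at $a\pi-\epsilon$ by exchanging two adjacent summands of the splitting over $[a\pi-\epsilon,(a+1)\pi-\epsilon]$.
This is~\eqref{eq:mutation}.

A Stokes system on $Y^\circ\times\bbR$ with underlying module $E$ is the same as a continuous lift of $Y^\circ\to\Conf_N$ to this covering.
Such lifts correspond to $\Gamma$-fixed points of the fibre.
A linear map that respects the flags in one chart respects them in every chart, so morphisms correspond as well.
Now apply Theorem~\ref{thm:stokes}.
\end{proof}

\subsection{An equivalence of recollements}
Recall that an idempotent $e$ of a ring $A$ gives a recollement of $A\Mods$, with closed part $(A/AeA)\Mods$ and open part $eAe\Mods$.
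Its functors $j_!$ and $j_*$ are $Ae\otimes_{eAe}-$ and $\Hom_{eAe}(eA,-)$ (see~\cite[Section 3]{Bap}).

Fix a chamber $C$.
The $i$th critical point stays in a single stratum $S_i$ as $y$ moves in $C$, and every stratum occurs.
By Proposition~\ref{prop:jump}, the module $e_{C,i}\bfE(\scrF)$ is a Morse group of $\scrF$ at $S_i$.
For a non-empty closed union of strata $Z$, the polynomial $g$ remains admissible, and we set $R_Z=R(Z,\calS|_Z,g)$.

\begin{theorem}\label{thm:recollement}
Let $e$ be a sum of distinct idempotents $e_{C,i}$ such that the corresponding strata $S_i$ have union $U=X\setminus Z$.
\begin{compactenum}[(1)]
\item The functor $\bfE$ identifies the recollement of $\Perv(X,\calS)$ along $Z$ and $U$ with the recollement of $R_k\Mods$ given by $e$.
\item There is a ring isomorphism $R/ReR\cong R_Z$.
\end{compactenum}
\end{theorem}
\begin{proof}
If $\scrF$ is supported on $Z$, then its Morse groups on $U$ vanish, and so $e\bfE(\scrF)=0$.
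Otherwise, some stratum in $U$ is open in the support of $\scrF$.
Near this stratum $\scrF$ is a non-zero shifted local system, so $e\bfE(\scrF)\ne0$.
Thus $\bfE$ identifies the two closed parts.
In any recollement, the open part is the Serre quotient by the closed part, and the remaining functors are adjoints.
This proves (1).

For (2), take $k=\bbZ$.
The module categories of $R/ReR$ and $R_Z$ are both equivalent to $\Perv(Z,\calS|_Z)$, and both forgetful functors correspond to $\bfE$.
Every ring is the endomorphism ring of the forgetful functor on its modules, so the two rings are isomorphic.
\end{proof}

\begin{corollary}\label{cor:ic}
Let $Z$ be the closure of a stratum $S$, and let $e$ be a generator of $R_Z$ whose critical point $p$ lies in $S$.
Then
\[
eR_Ze\cong\bbZ[\pi_1(S,p)].
\]
Let $A=R_Z\otimes k$.
The intersection cohomology complex of the local system on $S$ given by a $k[\pi_1(S,p)]$-module $M$ corresponds to the image of
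\[
Ae\otimes_{eAe}M\to\Hom_{eAe}(eA,M).
\]
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:recollement} to the open stratum $S$ of $Z$.
Near $p$, a perverse sheaf $\scrF$ on $Z$ is canonically a shifted constant sheaf on $S$.
So the proof of Proposition~\ref{prop:jump} gives an isomorphism $e\bfE(\scrF)\cong H^{-\dim S}(\scrF)_p$ that is natural in $\scrF$.
For $k=\bbZ$, this identifies the forgetful functor on $eR_Ze\Mods$ with the stalk functor on local systems.
Taking endomorphism rings gives the first statement.
The second holds because the intermediate extension is the image of $j_!\to j_*$.
\end{proof}

For the algebra of a real arrangement, the analogues of these two ring isomorphisms were posed as questions in~\cite[Section 6.1]{Bap}.

\section{Application to complex hyperplane arrangements}

\subsection{The algebra of an arrangement}
Consider any finite arrangement of affine hyperplanes in $X=V=\bbC^n$, and let $\calS$ be the stratification by the open parts of its flats.
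Choose a quadratic form $q$ that is non-degenerate on the direction space of every flat, including $V$.
For $v\in V$ and a flat $L$, let $v_L$ be the $q$-orthogonal projection of $v$ to $L$.
The complex squared distance
\[
c_L(v)=q(v-v_L)
\]
is a polynomial in $v$ of degree at most two.
On the set where these numbers are distinct, define chambers and walls as before, using the real quadrics $\im(c_L-c_{L'})=0$.

\begin{theorem}\label{thm:arrangement}
The category $\Perv(\bbC^n,\calS)$ is the module category of the $k$-algebra with one generator $e_{C,L}$ for each chamber $C$ and flat $L$, and with the following relations.
\begin{compactenum}[(1)]
\item For each $C$, the $e_{C,L}$ are orthogonal idempotents with sum $1$.
\item If a wall separates $C$ from $C'$, then $e_{C',L'}e_{C,L}=0$ unless $c_{L'}-c_L\in\bbR_{\ge0}$ on that wall.
\end{compactenum}
The plane curve of Theorem~\ref{thm:braid} may be taken to be the union of the graphs of the $c_L$ over a generic line.
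\end{theorem}
\begin{proof}
The variety $\Lambda$ is the union of the conormal bundles of the flats.
For $g=q$, each of them maps isomorphically onto $Y$, so $q$ is admissible.
Parametrise $Y$ by $y=-dq(v)$.
Then $f_y(z)=q(z-v)-q(v)$, with critical points $v_L$ and critical values $c_L(v)-q(v)$.
If these values are distinct, then so are the points $v_L$, and $\varpi$ is \'etale over $y$.
The common term $q(v)$ affects neither the differences nor the braid monodromy.
The result follows from Theorems~\ref{thm:main} and~\ref{thm:braid}.
\end{proof}

\subsection{$W$-equivariant perverse sheaves}
Now let the hyperplanes be linear, and let $W\subset GL(V)$ be a finite group that permutes them.
The main example is a complex reflection group acting on its reflection arrangement.
Let $\Perv_W(V,\calS)$ be the category of $W$-equivariant perverse sheaves.

\begin{theorem}\label{thm:equivariant}
There is a $W$-invariant admissible polynomial $g$.
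For any such $g$, the group $W$ acts on $R$ by $w\cdot e_{C,i}=e_{wC,i}$, and
\[
\Perv_W(V,\calS)\simeq(R_k\rtimes W)\Mods.
\]
If $Z$ is a $W$-stable closed union of strata, then the idempotent $e$ of Theorem~\ref{thm:recollement} gives the equivariant recollement along $Z$.
The same statements hold with $V$ replaced by any $W$-stable closed union of strata.
\end{theorem}
\begin{proof}
Consider the homogeneous invariants of degree $2|W|$.
They include the products $\prod_{w}(y\circ w)^2$ for $y\in Y$, so they have no base point on $\bbP(V)$.
By Bertini's theorem and Euler's identity, a generic such invariant $g$ has no critical point on $L\setminus\{0\}$ for any flat $L$.
So each homogeneous map $d(g|_L)\colon L\to L^*$ is finite.
This implies that $\varpi$ is finite.

Since $f_{wy}=f_y\circ w^{-1}$, the group $W$ permutes chambers and walls and preserves critical values.
So it acts on $R$.
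It also preserves the sets $\{\re g\le t\}$.
Transport of structure gives isomorphisms $\bfE(w_*\scrF)\cong\bfE(\scrF)$ that are compatible with composition and twist the action of $R$ by $w$.
So $\bfE$ induces an equivalence on equivariant objects, and equivariant $R_k$-modules are modules over $R_k\rtimes W$.
The modules killed by $e$ again correspond to the sheaves supported on $Z$, and we conclude as in Theorem~\ref{thm:recollement}.
These arguments apply unchanged to a $W$-stable closed union of strata.
\end{proof}

In particular, restriction from the closure of a $W$-orbit of strata to the orbit itself is given by an idempotent, and intermediate extension is given by the formula of Corollary~\ref{cor:ic}.
This is the kind of description asked for in~\cite[Section 6.2]{Bap}, with $R_k\rtimes W$ in place of Weissman's algebra.

\section{Further observations and questions}

\subsection{Perverse schobers}\label{subsec:schobers}
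Kapranov and Schechtman~\cite{Schobers} proposed that perverse sheaves should have categorical analogues, called perverse schobers.
In higher dimensions, definitions have been given in special cases, such as real arrangements~\cite{BKS} and symmetric powers of the line~\cite{DW}.
Categorical Stokes data and related transforms are studied in~\cite{Kuw,KSS,Oki}.
Theorem~\ref{thm:braid} suggests a definition for every $(X,\calS)$.

Let $\calD$ be an essentially small triangulated category.
Consider the semiorthogonal decompositions $\calD=\langle\calA_1,\ldots,\calA_N\rangle$ for which all iterated mutations exist and have admissible components.
We identify such a decomposition with the flag $\calD_j=\langle\calA_1,\ldots,\calA_j\rangle$.
The group $\Br_N$ acts on these flags by mutation~\cite{BK}: the generator $\sigma_j$ replaces $\calD_j$ by $\langle\calD_{j-1},\calA_{j+1}\rangle$.

\begin{definition}
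A \emph{perverse schober} on $(X,\calS)$, relative to $g$, is a category $\calD$ with such a decomposition that is fixed by $\Gamma$.
\end{definition}

\begin{proposition}\label{prop:schobers}\
\begin{compactenum}[(1)]
\item A perverse schober determines an object $\scrF$ of $\Perv(X,\calS)$ with $\bfE(\scrF)=K_0(\calD)\otimes k$.
\item For generic quadratic forms $g$, the subgroup $\Gamma$ is independent of $g$ up to conjugacy.
So the resulting notions of schober agree up to a mutation.
\end{compactenum}
\end{proposition}
\begin{proof}
Let $\delta\in\Br_N$ be the positive lift of the longest permutation.
It sends a flag $(\calD_j)$ to the flag of left orthogonals $({}^\perp\calD_{N-j})$.
Since $K_0$ is additive on semiorthogonal decompositions, the flags $F^a=K_0(\delta^a\calD_\bullet)\otimes k$ form a helix.
We have $K_0(\calA_{j+1})\otimes k=F^0_{j+1}\cap F^1_{N-j}$, so mutation by $\sigma_j$ changes $F^0$ as in~\eqref{eq:mutation}.
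The relation $\delta\sigma_j=\sigma_{N-j}\delta$ gives the same conclusion for every $F^a$.
So the construction is $\Br_N$-equivariant, and (1) follows from Theorem~\ref{thm:braid}.

The proof of Lemma~\ref{lem:admissible} works equally well for a convergent sequence of forms.
It shows that the maps $\varpi$ form a finite morphism in families, over a Zariski open set of quadratic forms.
The sets $Y^\circ$ then form an algebraic family with a map to $\Conf_N$.
Over a dense Zariski open set of forms, this family is a topological fibre bundle~\cite[Corollaire 5.1]{Ver}.
The base is connected, which proves (2).
\end{proof}

In Example~\ref{ex:line} we have $\Gamma=\langle\sigma_1^4\rangle\subset\Br_2$, so a schober is a $4$-periodic semiorthogonal decomposition.
For enhanced categories, these are equivalent to spherical functors~\cite{HLS,DKSS}.
This is the definition of~\cite{Schobers} for a disc with one marked point.
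We have not proved that the general definition is intrinsic or local, which leaves the following questions.

\begin{questions}\
\begin{compactenum}[(1)]
\item For enhanced categories, is the notion of perverse schober independent of the embedding $X\subset V$? Do perverse schobers form a stack on $X$?
\item For real arrangements, does it agree with the notion of~\cite{BKS}?
\end{compactenum}
\end{questions}

\subsection{Smaller presentations}
By Theorem~\ref{thm:main}, the Morita equivalence class of $R$ depends only on $(X,\calS)$.
The presentation depends on $g$, and it is usually far from minimal.
For an arrangement, its chambers are cut out by real quadrics, whereas the presentation of~\cite{KapS} uses only the oriented matroid.

\begin{question}
For a complex arrangement, can $q$ be chosen so that the presentation of Theorem~\ref{thm:arrangement} reduces to one indexed by the faces of a real hyperplane arrangement in $\bbR^{2n}$?
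\end{question}

\begin{thebibliography}{99}

\bibitem{BJL}
{\sc W.~Balser, W.~B. Jurkat, and D.~A. Lutz}, {\em Birkhoff invariants and Stokes' multipliers for meromorphic linear differential equations}, J. Math. Anal. Appl., 71 (1979), pp.~48--94.

\bibitem{Bap}
{\sc A.~Bapat}, {\em Recollement for perverse sheaves on real hyperplane arrangements}, J. Algebra, 568 (2021), pp.~61--90. Section numbers refer to arXiv:1810.13126.

\bibitem{Bei}
{\sc A.~A. Beilinson}, {\em How to glue perverse sheaves}, in $K$-theory, arithmetic and geometry, vol.~1289 of Lecture Notes in Math., Springer, 1987, pp.~42--51.

\bibitem{BBD}
{\sc A.~A. Beilinson, J.~Bernstein, and P.~Deligne}, {\em Faisceaux pervers}, Ast\'erisque, 100 (1982), pp.~5--171.

\bibitem{BEY}
{\sc Y.~Berest, A.~Eshmatov, and W.-K. Yeung}, {\em Perverse sheaves and knot contact homology}, C. R. Math. Acad. Sci. Paris, 355 (2017), pp.~378--399.

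\bibitem{BK}
{\sc A.~Bondal and M.~Kapranov}, {\em Representable functors, Serre functors, and mutations}, Math. USSR-Izv., 35 (1990), pp.~519--541.

\bibitem{BKS}
{\sc A.~Bondal, M.~Kapranov, and V.~Schechtman}, {\em Perverse schobers and birational geometry}, Selecta Math. (N.S.), 24 (2018), pp.~85--143.

\bibitem{Bra}
{\sc T.~Braden}, {\em Perverse sheaves on Grassmannians}, Canad. J. Math., 54 (2002), pp.~493--532.

\bibitem{BG}
{\sc T.~Braden and M.~Grinberg}, {\em Perverse sheaves on rank stratifications}, Duke Math. J., 96 (1999), pp.~317--362.

\bibitem{CV}
{\sc S.~Cecotti and C.~Vafa}, {\em On classification of $N=2$ supersymmetric theories}, Comm. Math. Phys., 158 (1993), pp.~569--644.

\bibitem{Dim}
{\sc A.~Dimca}, {\em Singularities and topology of hypersurfaces}, Universitext, Springer, 1992.

\bibitem{DKSS}
{\sc T.~Dyckerhoff, M.~Kapranov, V.~Schechtman, and Y.~Soibelman}, {\em Spherical adjunctions of stable $\infty$-categories and the relative S-construction}, arXiv:2106.02873.

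\bibitem{DW}
{\sc T.~Dyckerhoff and P.~Wedrich}, {\em Perverse schobers of Coxeter type $\mathbb{A}$}, arXiv:2504.08496.

\bibitem{GGM}
{\sc A.~Galligo, M.~Granger, and P.~Maisonobe}, {\em $\mathscr{D}$-modules et faisceaux pervers dont le support singulier est un croisement normal}, Ann. Inst. Fourier, 35 (1985), pp.~1--48.

\bibitem{GMV}
{\sc S.~Gelfand, R.~MacPherson, and K.~Vilonen}, {\em Perverse sheaves and quivers}, Duke Math. J., 83 (1996), pp.~621--643.

\bibitem{GS}
{\sc S.~Guillermou and P.~Schapira}, {\em Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, arXiv:1106.1576.

\bibitem{Gum}
{\sc S.~Guminov}, {\em Perverse sheaves on smooth toric varieties and stacks}, arXiv:2412.19787.

\bibitem{HLS}
{\sc D.~Halpern-Leistner and I.~Shipman}, {\em Autoequivalences of derived categories via geometric invariant theory}, Adv. Math., 303 (2016), pp.~1264--1299.

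\bibitem{Jou}
{\sc J.-P. Jouanolou}, {\em Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique}, in Algebraic $K$-theory I, vol.~341 of Lecture Notes in Math., Springer, 1973, pp.~293--316.

\bibitem{Schobers}
{\sc M.~Kapranov and V.~Schechtman}, {\em Perverse schobers}, arXiv:1411.2772.

\bibitem{KapS}
{\sc M.~Kapranov and V.~Schechtman}, {\em Perverse sheaves over real hyperplane arrangements}, Ann. of Math. (2), 183 (2016), pp.~619--679.

\bibitem{KSS}
{\sc M.~Kapranov, Y.~Soibelman, and L.~Soukhanov}, {\em Perverse schobers and the Algebra of the Infrared}, arXiv:2011.00845.

\bibitem{KS}
{\sc M.~Kashiwara and P.~Schapira}, {\em Sheaves on manifolds}, vol.~292 of Grundlehren Math. Wiss., Springer, 1990.

\bibitem{Kuw}
{\sc T.~Kuwagaki}, {\em Categorification of Legendrian knots}, Pure Appl. Math. Q., 16 (2020).

\bibitem{MV}
{\sc R.~MacPherson and K.~Vilonen}, {\em Elementary construction of perverse sheaves}, Invent. Math., 84 (1986), pp.~403--435.

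\bibitem{Mal}
{\sc B.~Malgrange}, {\em \'Equations diff\'erentielles \`a coefficients polynomiaux}, vol.~96 of Progr. Math., Birkh\"auser, 1991.

\bibitem{Oki}
{\sc Y.~Okitani}, {\em Microlocal perverse schobers and Radon transform}, arXiv:2609.19692.

\bibitem{Pol}
{\sc A.~Polishchuk}, {\em Perverse sheaves on a triangulated space}, Math. Res. Lett., 4 (1997), pp.~191--199.

\bibitem{Sab}
{\sc C.~Sabbah}, {\em Differential systems of pure Gaussian type}, Izv. Math., 80 (2016), pp.~189--220.

\bibitem{STZ}
{\sc V.~Shende, D.~Treumann, and E.~Zaslow}, {\em Legendrian knots and constructible sheaves}, Invent. Math., 207 (2017), pp.~1031--1133.

\bibitem{Tam}
{\sc D.~Tamarkin}, {\em Microlocal condition for non-displaceability}, arXiv:0809.1584.

\bibitem{Tei}
{\sc B.~Teissier}, {\em Vari\'et\'es polaires II}, in Algebraic geometry (La R\'abida, 1981), vol.~961 of Lecture Notes in Math., Springer, 1982, pp.~314--491.

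\bibitem{Tro}
{\sc D.~Trotman}, {\em Une version microlocale de la condition $(w)$ de Verdier}, Ann. Inst. Fourier, 39 (1989), pp.~825--829.

\bibitem{Ver}
{\sc J.-L. Verdier}, {\em Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math., 36 (1976), pp.~295--312.

\bibitem{Vyb}
{\sc M.~Vybornov}, {\em Perverse sheaves, Koszul IC-modules, and the quiver for the category $\mathscr{O}$}, Invent. Math., 167 (2007), pp.~19--46.

\bibitem{Wei}
{\sc M.~H. Weissman}, {\em Equivariant perverse sheaves on Coxeter arrangements and buildings}, arXiv:1706.07847.

\end{thebibliography}

\end{document}
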